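\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\tH}{\widetilde H}
\newcommand{\tE}{\widetilde{\mathcal E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{\em #1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt

\title[Metastability of attractive Bose gases]
{Metastability of attractive Bose gases and focusing Gross-Pitaevskii theory}
\author{Claude}
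\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ trapped bosons in $\R^3$ with a short range pair interaction
which may be purely attractive, so that the ground state is collapsed and the
Gross-Pitaevskii (GP) energy is unbounded below. We prove that potential wells
of the GP energy carry metastable phases of the $N$-body system. For the
interaction $N^{3\beta-1}V(N^\beta x)$ with any $0<\beta<1$, a condensate
prepared in a positive strict local minimizer persists for times
$\exp(cN^{1-\beta}\log N)$. In the GP scaling $\beta=1$, it persists for times
of order $N^{c\nu}$, provided that the inverse strength $\nu$ of the attraction
exceeds a universal constant. The scattering length may be negative. The lowest
metastable state has the locally minimal GP energy per particle, and it
condenses on the local minimizers. No stability of the Hamiltonian is assumed.
\end{abstract}

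\maketitle

\section{Introduction}

Gross-Pitaevskii (GP) theory has been derived from many-body quantum mechanics
along two lines. The static line, opened by Lieb, Seiringer and Yngvason
\cite{lsy,ls1}, determines the ground state energy of a dilute trapped Bose gas
and proves Bose-Einstein condensation. The dynamical line, developed by
Erd\H{o}s, Schlein and Yau \cite{esy1,esy2}, shows that a condensate evolves
according to the cubic nonlinear Schr\"odinger equation (NLS). Both concern
repulsive interactions, for which the total energy controls the kinetic energy.

For attractive interactions this control is lost, and the loss is visible in the
limiting equations. Chen, Pavlovi\'c and Tzirakis \cite{cpt} showed that
solutions of the $L^2$-critical and supercritical focusing GP hierarchies with
negative energy per particle and finite variance blow up. They also pointed out
that the passage from the $N$-body system to the focusing theory was not
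understood. Nevertheless, trapped condensates with negative scattering length
are observed in experiments \cite{bsh}. They are interpreted as metastable
states, described by \emph{local} minimizers of the GP energy \cite{rhbe,ul}.
Our aim is to derive this picture from the $N$-body Schr\"odinger equation.

We begin by describing the problem and the known results in more detail.

\noindent{\em (i) }\underline{\em The $N$-body system and its GP limit.}
Let $h=-\Delta+U$ on $L^2(\R^3)$, where $U$ is a trap. On the space
$L^2_s(\R^{3N})$ of symmetric wave functions, consider
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N h_{x_j}+\frac1N\sum_{i<j}V_\ell(x_i-x_j),
\qquad V_\ell(x)=\ell^{-3}V(x/\ell).
\end{equation}
The usual choices of the range are $\ell=N^{-\beta}$ with $0<\beta<1$, and the
GP scaling $\ell\sim1/N$. As $N\to\infty$, the BBGKY hierarchy for the marginal
density matrices formally becomes the GP hierarchy
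\begin{equation}\label{GPh}
i\partial_t\gamma^{(k)}=\sum_{j=1}^k[h_{x_j},\gamma^{(k)}]
+b\sum_{j=1}^k\Tr_{k+1}[\delta(x_j-x_{k+1}),\gamma^{(k+1)}].
\end{equation}
Here $b=\int V$ for $\beta<1$, while $b$ is $8\pi$ times the scattering length
in the GP scaling. Factorized solutions correspond to solutions of
$i\partial_tu=hu+b|u|^2u$, whose energy is
\begin{equation}\label{EGP}
\cE(u)=\la u,hu\ra+\frac b2\int|u|^4 .
\end{equation}

\noindent{\em (ii) }\underline{\em Collapse.}
If $b<0$, then $\cE$ is unbounded below on the unit sphere of $L^2$. The
$N$-body system is unstable as well. When $\int V<0$, product states whose width
is a large multiple of $\ell$ have energy below $-cN\ell^{-3}$. More generally,
Seiringer \cite{se} proved that a negative scattering length forces the
existence of bound clusters. A local minimizer of $\cE$ can therefore only
describe highly excited states of $H_N$, and the variational principle for $H_N$
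says nothing about it.

\noindent{\em (iii) }\underline{\em Earlier results for attractive interactions.}
The focusing NLS was derived in one and two dimensions by Chen and Holmer
\cite{ch1,ch2}, and in two dimensions up to the blowup time by Bo{\ss}mann,
Dietze and Nam \cite{bdn}. In three dimensions, Pickl \cite{pi} and Chong
\cite{cho} treated ranges of $\beta$ below $\frac12$. Yin \cite{yin} and Jeblick
and Pickl \cite{jp} allowed the potential to have a negative part, under
conditions which make the system stable and the scattering length nonnegative.
Triay and Visconti \cite{tv} studied attractive gases stabilized by a three-body
repulsion. For $\beta=0$, where there is no collapse, Nam and Seiringer
\cite{ns} constructed approximate eigenstates near stationary solutions of the
Hartree equation. To our knowledge, metastability has not been established for
the unstable Hamiltonian \eqref{HN} for any $\beta>0$.

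\noindent\underline{\em Metastable states.}
In this paper, we obtain the following results.
\begin{itemize}
\item[{\em (1)}]
A condensate prepared in a positive strict local minimizer of $\cE$ stays there
up to the time $\tau_N=\ell^{-c\nu}$, where $\nu\sim N\ell$ is a lower bound on
the size of a bound cluster. This covers every bounded, even, compactly
supported $V$ when $\beta<1$. In the GP scaling, it covers all such $V$ whose
negative part is below a universal threshold.
\item[{\em (2)}]
To a potential well of $\cE$ there corresponds a subspace of $L^2_s(\R^{3N})$
which is almost invariant up to the time $\tau_N$. For data in this subspace,
the kinetic energy per particle stays bounded up to that time. For the lowest
state in the subspace, we prove the GP energy asymptotics and condensation. This
is the counterpart of \cite{lsy,ls1} for negative scattering length.
\end{itemize}

The proofs draw on several older ideas. Describing a metastable phase by
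restricting the configurations goes back to Penrose and Lebowitz \cite{pl}. The
comparison with an operator whose exterior region has been filled in comes from
the theory of shape resonances \cite{cdks}, and we use the exponential weights
of Agmon \cite{ag} and Davies \cite{da}. For the energy, we freeze all particles
but one, as in Dyson's method \cite{dy,ls2}, and pass to the limit with the
quantum de Finetti theorem, as in \cite{lnr,nrs}. Dyson's lemma needs $V\geq0$.
We replace it by a corrector of the kind used in homogenization \cite{cm}. The
main new point is a restriction on the number of particles in balls of
\emph{all} radii, which is strong enough to stabilize the gas and can only be
violated by tunneling.

\subsection*{Organization of the paper}
Section \ref{sec-def} contains the assumptions and some preliminaries, and
Section \ref{sec-results} the main theorems. In Section \ref{sec-stab} we
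construct a stable auxiliary Hamiltonian, and in Section \ref{sec-energy} we
bound it below by the GP energy. The tunneling estimates are proved in Section
\ref{sec-tunnel}. Section \ref{sec-meta} completes the proofs.

\section{The model and preliminaries}\label{sec-def}

We assume that $U\in L^\infty_{\rm loc}(\R^3)$, $U\geq0$, and $U(x)\to\infty$ as
$|x|\to\infty$. The form domain $\Sigma$ of $h$ is then compactly embedded in
$L^2$ and in $L^4$. We write $\cS=\{u\in\Sigma:\|u\|_2=1\}$ and
$r\vee r'=\max\{r,r'\}$.

The potential $V$ is real, even, bounded, and supported in the unit ball $B_1$.
Its negative part $V_-=(-V)\vee0$ is nonzero. The range $\ell=\ell_N$ satisfies
\begin{equation}\label{scaling}
\ell\to0,\qquad N\ell\to R\in(0,\infty]\qquad(N\to\infty),
\end{equation}
with the convention $1/\infty=0$. We set
\begin{equation}\label{nu}
A=\sup_x\int\frac{V_-(y)}{|x-y|}\,dy,\qquad \nu=\nu_N=\frac{N\ell}{A},
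\end{equation}
and we always assume that $\nu\geq1$. Taking $x=0$ shows that $\|V_-\|_1\leq A$.
Treating $|x|\leq2\ell$ and $|x|>2\ell$ separately, we find
\begin{equation}\label{single}
\int\frac{(V_\ell)_-(y)}{|x-y|}\,dy\leq\frac{2A}{|x|\vee\ell}.
\end{equation}

Let $G(x)=(4\pi|x|)^{-1}$. We will use two standard form inequalities. The Schur
test for the kernel $w^{1/2}(x)G(x-y)w^{1/2}(y)$ gives
\begin{equation}\label{schur}
w\leq\|G*w\|_\infty(-\Delta)\qquad(w\geq0).
\end{equation}
Hardy's inequality on unit cubes gives a universal $\alpha\in(0,1]$ such that
\begin{equation}\label{hardy}
4\alpha^2d_y^{-2}\leq1-\Delta,\qquad d_y(x):=\operatorname{dist}(x,y+\Z^3),
\end{equation}
for all $y\in\R^3$.

Next, we define the coupling constant. The map
\begin{equation}\label{fredholm}
\psi\mapsto\psi+\tfrac1{2R}\,G*(V\psi)
\end{equation}
is invertible on $L^\infty(B_1)$. Indeed, it is a compact perturbation of the
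identity. An element of its kernel extends to an $\dot H^1$ solution of
$-\Delta\psi+\frac1{2R}V\psi=0$, which vanishes by \eqref{schur} since $R\geq A$.
Hence there is a unique bounded $f$ on $\R^3$ with
\begin{equation}\label{scatt}
f=1-\tfrac1{2R}\,G*(Vf),\qquad\text{and we put}\quad b=\int Vf .
\end{equation}
The function $f$ is even, and $f=1$ if $R=\infty$. From now on, $\cE$ is the
functional \eqref{EGP} with this $b$, which may have either sign.

\begin{definition}\label{def-well}
For a real $\rho_0\in L^2(\R^3)$ and $\delta>0$, let
$\theta(u)=\||u|^2-\rho_0\|_2$. We call $\cB=\{u\in\cS:\theta(u)\leq\delta\}$ a
well if
\[
e_0:=\inf_{\cB}\cE\;<\;e_*:=\inf\{\cE(u):u\in\cS,\ \theta(u)=\delta\}.
\]
\end{definition}

Both numbers are finite and attained. Here one uses that $\theta$ is continuous
and unbounded on the connected set $\cS$, and that bounds on $\theta(u)$ and
$\cE(u)$ give a bound on $u$ in $\Sigma$.

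We call $\phi\in\cS$ a strict local minimizer if $\cE(u)>\cE(\phi)$ for all
$u\in\cS$ in a $\Sigma$-neighborhood of $\phi$ which are not multiples of $\phi$.

\begin{lemma}\label{lem-local}
Every strict local minimizer $\phi\geq0$ lies in a well in which it is, up to a
constant phase, the only minimizer of $\cE$.
\end{lemma}

\begin{proof}
By the Euler-Lagrange equation and Harnack's inequality, $\phi$ is continuous
and strictly positive. Take $\rho_0=\phi^2$. Suppose that $u_n\in\cS$,
$\theta(u_n)\to0$ and $\cE(u_n)\leq\cE(\phi)$. Then $|u_n|\to\phi$ in $L^4$.
Since $\cE(|u_n|)\leq\cE(u_n)$, we also have
$\limsup\||u_n|\|_\Sigma\leq\|\phi\|_\Sigma$, so $|u_n|\to\phi$ in $\Sigma$.
For large $n$ it follows that $|u_n|=\phi$, and then
\[
0\geq\cE(u_n)-\cE(\phi)=\int\phi^2|\nabla(u_n/\phi)|^2 .
\]
Thus, for small $\delta$, the only $u\in\cB$ with $\cE(u)\leq\cE(\phi)$ are
multiples of $\phi$. As the infimum $e_*$ is attained, $e_*>e_0$.
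\end{proof}

For $\Psi\in L^2_s(\R^{3N})$, not necessarily normalized, let
$\gamma^{(k)}_\Psi=\Tr_{k+1,\dots,N}|\Psi\ra\la\Psi|$. We recall the quantum de
Finetti theorem in the following form, see \cite{hm} and \cite[Section 2]{lnr}.

\begin{theorem}\label{thm-dF}
Assume that $\|\Psi_N\|^2+\Tr(h\gamma^{(1)}_{\Psi_N})$ is bounded. Then there
are a subsequence and a finite Borel measure $\mu$ on $\cS$, with
$\int\la u,hu\ra d\mu<\infty$, such that
\begin{equation}\label{dF}
\gamma^{(k)}_{\Psi_N}\to\int|u\ra\la u|^{\otimes k}\,d\mu(u)
\quad\text{in trace norm, for every }k.
\end{equation}
\end{theorem}

We refer to $\mu$ as a de Finetti measure of $(\Psi_N)$. If \eqref{dF} holds,
$m$ is a bounded real Borel function on $\R^6$, and $\xi\in C(\R)$, then
\begin{equation}\label{law}
\Big\la\Psi_N,\xi\Big(\frac1{N^2}\sum_{i,j}m(x_i,x_j)\Big)\Psi_N\Big\ra
\to\int\xi\Big(\iint m(x,y)|u(x)|^2|u(y)|^2\Big)d\mu(u).
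\end{equation}
For polynomials $\xi$ this follows by expanding the powers, and the general case
follows from the Weierstrass theorem.

Finally, we introduce the restriction on configurations.

\begin{definition}\label{def-dilute}
Let $K>0$. A family $Y=(y_j)$ of at most $N$ points of $\R^3$ is dilute if
\begin{equation}\label{dilute}
n_Y(y,r):=\#\{j:|y_j-y|\leq r\}\leq\nu+KNr^{3/2}
\quad\text{for all }y\in\R^3,\ r\geq\ell .
\end{equation}
We write $\cD=\cD_K$ for the set of $X\in\R^{3N}$ which are not dilute.
A sequence of normalized $\Psi_N\in L^2_s(\R^{3N})$ is a gas state condensed in
$\phi\in\cS$ if, for some $K$,
\begin{equation}\label{gas}
\la\phi,\gamma^{(1)}_{\Psi_N}\phi\ra\to1,\qquad
\frac1N\la\Psi_N,H_N\Psi_N\ra\to\cE(\phi),\qquad
\ell^{-3}\|\1_{\cD}\Psi_N\|^2\to0 .
\end{equation}
\end{definition}

The first two conditions in \eqref{gas} are customary for repulsive gases
\cite{esy2}. The third one excludes droplets in the initial state, and it
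remains true if $K$ is increased. Note also that subfamilies of dilute families
are dilute.

\section{Statement of the main results}\label{sec-results}

There are universal constants $c>0$ and $\nu_0\geq1$ for which the next two
theorems hold. In both of them, we make the assumptions of Section
\ref{sec-def}, we suppose that $\nu_N\geq\nu_0$ for large $N$, and we put
\begin{equation}\label{tau}
\tau_N=\ell^{-c\nu_N}.
\end{equation}
The first theorem concerns the lifetime of a condensate.

\begin{theorem}\label{thm-life}
Let $\phi\in\cS$, and let $\Psi_N$ be either $\phi^{\otimes N}$ or a gas state
condensed in $\phi$. Denote the marginals of $e^{-itH_N}\Psi_N$ by
$\gamma_N^{(k)}(t)$.
\begin{itemize}
\item[(a)] If $\phi\geq0$ is a strict local minimizer of $\cE$, then for every $k$,
\[
\lim_{N\to\infty}\ \sup_{|t|\leq\tau_N}
\Tr\big|\gamma_N^{(k)}(t)-|\phi\ra\la\phi|^{\otimes k}\big|=0 .
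\]
\item[(b)] More generally, let $\phi$ belong to a well $\cB$, with
$\cE(\phi)<e_*$, and let $|t_N|\leq\tau_N$. Then every subsequence has a further
subsequence along which
$\gamma_N^{(k)}(t_N)\to\int|u\ra\la u|^{\otimes k}d\mu(u)$ in trace norm for all
$k$, where $\mu$ is a probability measure on $\cB$ with
$\int\cE\,d\mu\leq\cE(\phi)$.
\end{itemize}
\end{theorem}

In case (a), the limit is a stationary solution of \eqref{GPh}. The second
theorem describes the metastable phase itself.

\begin{theorem}\label{thm-phase}
Let $\cB$ be a well, and let $e_0<e_1<e_*$. There are operators $\tH_N$, which
differ from $H_N$ by bounded nonnegative potentials, such that the following
holds for $P_N=\1(\tH_N\leq Ne_1)$ and large $N$.
\begin{itemize}
\item[(i)] $\|(H_N-\tH_N)P_N\|\leq\tau_N^{-2}$.
\item[(ii)] If $\Psi=P_N\Psi$ is normalized, $|t|\leq\tau_N$, and
$\Psi(t)=e^{-itH_N}\Psi$, then
\[
\|\Psi(t)-e^{-it\tH_N}\Psi\|\leq\tau_N^{-1},\qquad
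\Tr\big(h\gamma^{(1)}_{\Psi(t)}\big)\leq C,
\]
with $C$ independent of $N$, $t$ and $\Psi$.
\item[(iii)] The lowest eigenvalue $E_N$ of $\tH_N$ and its normalized
eigenvector $\Phi_N$ satisfy
\[
\lim_{N\to\infty}E_N/N=e_0,\qquad\|(H_N-E_N)\Phi_N\|\leq\tau_N^{-2}.
\]
Every de Finetti measure of $(\Phi_N)$ is carried by the minimizers of $\cE$ in
$\cB$.
\item[(iv)] If $\phi\in\cB$ and $\cE(\phi)<e_1$, then
$\|(1-P_N)\phi^{\otimes N}\|\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
For $\ell=N^{-\beta}$ with $0<\beta<1$, the condition on $\nu_N$ is automatic,
and $\tau_N=\exp(c\beta A^{-1}N^{1-\beta}\log N)$. The interaction
$N^2\mathcal V(Nx)$, with $\mathcal V$ supported in $|x|\leq R$, corresponds to
$\ell=R/N$ and $V=R^3\mathcal V(R\,\cdot)$. Then $b=8\pi\mathfrak a$, where
$\mathfrak a$ is the scattering length of $-\Delta+\frac12\mathcal V$, and
\[
\frac1\nu=\sup_x\int\frac{\mathcal V_-(y)}{|x-y|}\,dy,\qquad\tau_N=(N/R)^{c\nu}.
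\]
The size of $\mathcal V_+$ is unrestricted. The potentials
$\mathcal V=-\epsilon R^{-2}\1_{|x|\leq R}$ realize every $\mathfrak a<0$ with
arbitrarily large $\nu$.
\end{remark}

\begin{remark}
For $b\geq0$, the GP minimizer lies in a well by Lemma \ref{lem-local}. Since
$e_0$ and $e_*$ are continuous in $b$, every trap also has a well for small
$b<0$. The theorems apply for as long as a well exists. For the harmonic trap,
the range of couplings with a stable condensate was computed numerically in
\cite{rhbe}.
\end{remark}

\begin{remark}
By \eqref{schur}, no cluster of at most $8\pi\nu$ particles is bound by the
interaction. If $\int V<0$, product trial states show that $C_V\nu$ particles
are bound. In a product state, $n\sim\nu$ particles meet within distance $\ell$
with probability roughly $(N\ell^3/n)^n\approx\ell^{2n}$. This suggests that
$\log\tau_N$ has the correct order, but we do not prove an upper bound on the
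lifetime. In the GP scaling, potentials which bind small clusters are not
covered.
\end{remark}

To explain the proofs, we recall the potential well argument for the NLS
\cite{ps,cl}. A solution which starts in $\cB$ with energy below $e_*$ cannot
reach the sphere $\theta=\delta$, because its energy is conserved. For $N$
particles, this sphere becomes a barrier of height proportional to $N$, and the
amplitude for crossing it is exponentially small in $N$. However, the density
of $N$ points can only be compared with $\rho_0$ after smoothing, and smoothing
does not see small droplets. A droplet of radius $r$ can collapse once it
contains about $Nr$ particles. Assembling it costs a kinetic energy of order
$N/r$, so it is also separated from the gas by a barrier, which becomes thinner
as $r$ decreases. Condition \eqref{dilute} places a wall inside each of these
barriers. The weakest one occurs at $r\sim\ell$, and it determines $\tau_N$.

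\section{Stability of dilute configurations}\label{sec-stab}

In this section, we construct $\tH_N$ and show that it controls the kinetic
energy.

\subsection{One-body estimates}
Suppose that $F$ is bounded below by a positive constant, and that $F$,
$\nabla F$ and $\Delta F$ are bounded. Integration by parts gives, for
$\psi\in H^1(\R^3)$,
\begin{equation}\label{gsr}
\int|\nabla\psi|^2=\int|\nabla\psi-\psi\nabla\log F|^2-\int\frac{\Delta F}{F}|\psi|^2 .
\end{equation}
Fix a radial $\chi\in C_c^\infty(\{|x|<\frac12\})$ with $\chi\geq0$ and
$\int\chi=1$. For $s>0$, let
\[
\chi_s=s^{-3}\chi(\cdot/s),\qquad\zeta_s=\chi_s*\chi_s,\qquad\Gamma_s=G-G*\zeta_s .
\]
By Newton's theorem, $0\leq\Gamma_s\leq G\1_{|x|\leq s}$.

\begin{lemma}\label{lem-form}
If $w\geq0$ and $\Gamma_s*w\leq\frac14$, then $w\leq-\frac12\Delta+2\,\zeta_s*w$.
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $w$ is bounded with compact support.
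The function $F=\frac14+\Gamma_s*w$ takes values in $[\frac14,\frac12]$, and
$-\Delta F=w-\zeta_s*w$. Hence \eqref{gsr} gives $-\Delta\geq2w-4\,\zeta_s*w$.
\end{proof}

If $Y$ is dilute, $r_1\geq\ell$ and $r>0$, then for all $x$,
\begin{equation}\label{sum}
\frac1N\sum_{|x-y_j|\leq r}\frac1{|x-y_j|\vee r_1}
\leq\frac{\ell}{Ar_1}+3K\sqrt{r\vee r_1}.
\end{equation}
Indeed, we may assume that $r\geq r_1$. The sum then equals
$r^{-1}n_Y(x,r)+\int_{r_1}^rt^{-2}n_Y(x,t)\,dt$, and we insert \eqref{dilute}.

\subsection{The auxiliary Hamiltonian}
Fix a well $\cB$ and numbers $e_0<e_1<e_2<e_*$. We make the following choices,
in this order and independently of $N$.

(a) Choose $0<\kappa<\delta/6$ such that
\begin{equation}\label{shell}
\cE(u)\geq e_2\quad\text{if }u\in\cS\text{ and }\delta-6\kappa\leq\theta(u)\leq\delta .
\end{equation}
If this were impossible, compactness would produce $u\in\cS$ with
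$\theta(u)=\delta$ and $\cE(u)\leq e_2$.

(b) Put $A_1=A\vee|b|$, $C_0=A_1(\delta+\|\rho_0\|_2)^2$ and $C_1=C_0+|e_*|+3$.
Choose a continuous $p\geq0$ with
\[
p(t)=0\ \ (t\leq\delta-2\kappa),\qquad
p(t)=A_1(t+\|\rho_0\|_2)^2+|e_*|\ \ (t\geq\delta-\kappa).
\]
Then, for every $\rho\in L^2$,
\begin{equation}\label{pen}
p(\|\rho-\rho_0\|_2)\geq A_1\|\rho\|_2^2-C_0 .
\end{equation}

(c) In Definition \ref{def-dilute}, take any $K\geq9C_1/\alpha^2$.

(d) Write $\theta_s(u)=\|\chi_s*|u|^2-\rho_0\|_2$, and take $s\in(0,1)$ with
\begin{equation}\label{schoice}
6A_1K\sqrt s\leq1,\qquad
|\theta_s(u)-\theta(u)|\leq\kappa\ \text{ if }u\in\cS,\ \la u,hu\ra\leq2C_1 .
\end{equation}
These $u$ form a compact subset of $L^4$, so all sufficiently small $s$ are
admissible.

For $X=(x_1,\dots,x_N)$, let $\rho_X=\frac1N\sum_j\chi_s(\cdot-x_j)$ and
$\Theta(X)=\|\rho_X-\rho_0\|_2$. With $\Lambda=\|V\|_\infty\ell^{-3}$, we define
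\begin{equation}\label{Htilde}
\tH_N=H_N+N\Lambda\1_\cD+Np(\Theta),\qquad\tE(u)=\cE(u)+p(\theta_s(u)).
\end{equation}
The function $\Theta$ is bounded uniformly in $N$. Its square has the form
appearing in \eqref{law}, with
$m(x,y)=\la\chi_s(\cdot-x)-\rho_0,\chi_s(\cdot-y)-\rho_0\ra$. The limiting
version of \eqref{dilute} defines the set
\[
\cS_K=\Big\{u\in\cS:\int_{|x-y|\leq r}|u(x)|^2dx\leq Kr^{3/2}
\text{ for all }y\in\R^3,\ r>0\Big\}.
\]

\begin{proposition}\label{prop-coer}
For large $N$,
\begin{equation}\label{coer}
\tH_N\geq\frac12\sum_{j=1}^Nh_{x_j}+\frac12N\Lambda\1_\cD-(C_0+1)N .
\end{equation}
For $u\in\cS_K$,
\begin{equation}\label{coer2}
\frac{A_1}2\|u\|_4^4\leq\frac12\|\nabla u\|_2^2+A_1\|\chi_s*|u|^2\|_2^2,
\qquad\tE(u)\geq\frac12\la u,hu\ra-C_0 .
\end{equation}
\end{proposition}

\begin{proof}
For a family $Y$, put
\begin{equation}\label{WY}
W_Y=\frac1{2N}\sum_jV_\ell(\cdot-y_j),\qquad
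w_Y=\frac1{2N}\sum_j(V_\ell)_-(\cdot-y_j).
\end{equation}
If $X^i$ denotes $X$ with $x_i$ removed, then $H_N=\sum_i(h_{x_i}+W_{X^i}(x_i))$,
and $W_Y\geq-w_Y$. We fix $Y=X^i$ and estimate the $i$-th term as a form in $x_i$.

If $Y$ is not dilute, then $X\in\cD$ for every $x_i$, and $w_Y\leq\Lambda/2$.
If $Y$ is dilute and $\ell\leq s$, then \eqref{single}, \eqref{sum} and
\eqref{schoice} give
\[
\Gamma_s*w_Y(x)\leq\frac A{4\pi N}\sum_{|x-y_j|\leq2s}\frac1{|x-y_j|\vee\ell}
\leq\frac{1+3AK\sqrt{2s}}{4\pi}\leq\frac14 .
\]
Hence Lemma \ref{lem-form} applies. Moreover, since $\|V_-\|_1\leq A$,
\[
\sum_i2\,\zeta_s*w_{X^i}(x_i)
\leq\frac AN\sum_{i,j}\big(\zeta_s(x_i-x_j)+\ell\|\nabla\zeta_s\|_\infty\big)
=AN\|\rho_X\|_2^2+o(N).
\]
Summing over $i$ and using \eqref{pen}, we obtain \eqref{coer}.

For $u\in\cS_K$, the computation leading to \eqref{sum} gives
$\Gamma_s*|u|^2\leq3K\sqrt s/(4\pi)$. Lemma \ref{lem-form} with
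$w=\frac{A_1}2|u|^2$ proves the first inequality in \eqref{coer2}. The second
follows from the first and \eqref{pen}.
\end{proof}

The constant $C_0$ does not depend on $K$ or $s$. This will allow us to place
the walls \eqref{dilute} in a region which is energetically forbidden.

\begin{lemma}\label{lem-low}
Suppose that either $u\in\cS_K$ and $\tE(u)<e_2$, or $u\in\cB$ and $\cE(u)<e_2$.
Then $u\in\cB$, $\|u\|_{H^1}^2\leq C_1$, $\theta_s(u)<\delta-5\kappa$, and
$\tE(u)=\cE(u)$.
\end{lemma}

\begin{proof}
In the first case, \eqref{coer2} gives $\la u,hu\ra\leq2C_1$. It also gives
$\theta_s(u)<\delta-\kappa$, since otherwise $\tE(u)\geq|e_*|$ by the choice of
$p$. Then $\theta(u)<\delta$ by \eqref{schoice}, and we are in the second case.

In the second case, $\la u,hu\ra\leq|e_*|+C_0$. By \eqref{shell} we have
$\theta(u)<\delta-6\kappa$, and the remaining claims follow from \eqref{schoice}.
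\end{proof}

\section{The Gross-Pitaevskii energy}\label{sec-energy}

In this section, we prove the lower bound which identifies the coupling
constant $b$.

\begin{proposition}\label{prop-lower}
Let $\Psi_N\in L^2_s(\R^{3N})$ satisfy $\|\Psi_N\|\leq1$ and
$\la\Psi_N,\tH_N\Psi_N\ra\leq CN$. Then $(\Psi_N)$ has de Finetti measures. Each
such measure $\mu$ is carried by $\cS_K$, and along the corresponding
subsequence,
\[
\liminf_{N\to\infty}\frac1N\la\Psi_N,\tH_N\Psi_N\ra\geq\int\tE\,d\mu .
\]
\end{proposition}

\begin{proof}
We write $\Psi=\Psi_N$, and $\la\,\cdot\,\ra$ for expectations in $\Psi$. By
\eqref{coer},
\begin{equation}\label{apriori}
\la h_{x_1}\ra\leq C,\qquad\la\1_\cD\ra\leq C\ell^3 .
\end{equation}
Thus Theorem \ref{thm-dF} applies. For a ball $B$ of radius $r$, we use
\eqref{law} with $m(x,y)=\1_B(x)$ and $\xi(t)=(t-Kr^{3/2})_+$. Since
$\nu/N\to0$, we get $\int_B|u|^2\leq Kr^{3/2}$ for $\mu$-almost every $u$. A
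countable dense family of balls shows that $\mu$ is carried by $\cS_K$. In
particular, $\int\|u\|_4^4\,d\mu<\infty$ by \eqref{coer2}.

By \eqref{law}, $\la p(\Theta)\ra\to\int p(\theta_s)\,d\mu$. By truncating $U$,
$\liminf\la U(x_1)\ra\geq\int\la u,Uu\ra d\mu$. With $Y=(x_2,\dots,x_N)$, it
therefore remains to prove that
\begin{equation}\label{goal}
\liminf\big\la-\Delta_{x_1}+W_Y(x_1)+\Lambda\1_\cD\big\ra
\geq\int\Big(\|\nabla u\|_2^2+\frac b2\|u\|_4^4\Big)d\mu .
\end{equation}
We fix $0<\sigma\leq s$ and take $N$ large depending on $\sigma$. Constants $C$
and $O(\cdot)$ terms are uniform in $\sigma$, $N$ and $Y$, while $C_\sigma$ may
depend on $\sigma$.

\step{The corrector.}
Let $G_\sigma(x)=e^{-|x|/\sigma}G(x)$, and let $Y$ be dilute. We integrate
\eqref{sum}, with $r_1=\ell$, against $\sigma^{-1}e^{-r/\sigma}dr$. This gives
\[
D_Y(x):=\frac1N\sum_j\frac{e^{-|x-y_j|/\sigma}}{|x-y_j|\vee\ell}
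\leq\frac1A+6K\sqrt\sigma\leq\frac2A .
\]
By \eqref{single} and its analogue for $|V|$,
\begin{equation}\label{kato}
G_\sigma*w_Y\leq\frac{3A}{4\pi}D_Y\leq\frac12,\qquad G_\sigma*|W_Y|\leq CD_Y\leq C .
\end{equation}
Let $\mathsf b_t$ be Brownian motion with generator $\Delta$, and let $T$ be an
independent exponential time of mean $\sigma^2$. The process killed at $T$ has
Green's function $G_\sigma$. We define
\[
F(x)=F_Y(x)=\mathbb E_x\exp\Big(-\int_0^TW_Y(\mathsf b_t)\,dt\Big).
\]
Jensen's inequality and \eqref{kato} give $F\geq1/C$. For an upper bound we use
Khas'minskii's argument (see \cite{si}): after replacing $-W_Y$ by $w_Y$, the
Markov property bounds the $n$-th term of the exponential series by $2^{-n}$.
Thus $F\leq2$. Taking expectations in
$1-e^{-\int_0^TW_Y}=\int_0^TW_Y(\mathsf b_t)e^{-\int_t^TW_Y}dt$, we find
\begin{equation}\label{Feq}
F=1-G_\sigma*(W_YF),\qquad\Delta F=W_YF+\sigma^{-2}(F-1).
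\end{equation}
We put
\[
\Upsilon_Y=\frac{1-F}{\sigma^2F}=\frac{G_\sigma*(W_YF)}{\sigma^2F},
\qquad\text{so that }|\Upsilon_Y|\leq C_\sigma .
\]
If $Y$ is not dilute, then $W_Y+\Lambda\1_\cD\geq0$, and we set $F_Y=1$,
$\Upsilon_Y=0$. Now \eqref{gsr} yields
\begin{equation}\label{split}
\big\la-\Delta_{x_1}+W_Y(x_1)+\Lambda\1_\cD\big\ra
\geq\|\nabla_{x_1}\Psi-\Psi\nabla\log F_Y(x_1)\|^2+\la\Upsilon_Y(x_1)\ra .
\end{equation}

\step{The kinetic term.}
By \eqref{Feq}, $\|\log F\|_2\leq C\|G_\sigma\|_2\|W_Y\|_1\leq C\sqrt\sigma$.
For $\varphi\in C_c^\infty(\R^3)$, integration by parts gives
\[
\Big|\int\overline\varphi\,\psi\,\nabla\log F\Big|
\leq\|\nabla(\overline\varphi\psi)\|_2\|\log F\|_2
\leq C_\varphi\sqrt\sigma\,\|\psi\|_{H^1}.
\]
Let $\Pi$ be the orthogonal projection onto a finite dimensional subspace of
$C_c^\infty(\R^3)$, acting in $x_1$. Using \eqref{apriori}, we obtain
\begin{equation}\label{kin}
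\|\nabla_{x_1}\Psi-\Psi\nabla\log F_Y(x_1)\|
\geq\|\Pi\nabla_{x_1}\Psi\|-C_\Pi\sqrt\sigma .
\end{equation}
Since $\Pi\nabla$ is bounded,
$\|\Pi\nabla_{x_1}\Psi\|^2\to\int\|\Pi\nabla u\|_2^2\,d\mu$.

\step{Free points.}
We say that $x$ is free for a family $Y$ if $n_Y(x,\ell^{3/4})\leq N\ell^{5/4}$.
By Chebyshev's inequality, the points which are not free form a set of measure
at most $C\ell$. The inequalities of H\"older and Sobolev therefore give
\begin{equation}\label{rare}
\big\la\1(x_1\text{ is not free for }Y)\big\ra
\leq C\ell^{2/3}\|\nabla_{x_1}\Psi\|^2\to0 .
\end{equation}
Call an index $j$ regular if $y_j$ is free for $Y^j$, the family $Y$ with $y_j$
removed. Let $N\iota(Y)$ be the number of irregular indices. A point which is
not free stays so when the family is enlarged. Hence \eqref{rare} and the
symmetry of $\Psi$ imply that $\la\iota(Y)\ra\to0$.

Suppose that $Y$ is dilute and that $x$ is free for $Y$. We separate the points
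within distance $\ell^{3/4}$ of $x$, and apply \eqref{sum} with $r_1=\ell^{3/4}$
to the others. For all $r>0$, this gives the first bound in
\begin{equation}\label{free}
\frac1N\sum_{|x-y_j|\leq r}\frac1{|x-y_j|\vee\ell}\leq C(\ell^{1/4}+\sqrt r),
\qquad D_Y(x)\leq C\sqrt\sigma .
\end{equation}
The second follows by integrating in $r$ as before. In particular,
$F(x)=1+O(\sqrt\sigma)$.

\step{The interaction term.}
Let $Y$ be dilute, and put
\[
F_j(z)=F(y_j+\ell z),\qquad q_j=\frac12\int VF_j .
\]
We always have $|q_j|\leq C$. If $j$ is regular, then \eqref{free} gives
$D_{Y^j}(y_j)\leq C\sqrt\sigma$. Each summand of $D_{Y^j}$ changes by a bounded
factor on the ball $|x-y_j|\leq\ell$, so the same bound holds on that ball.
Isolating the $j$-th term in \eqref{Feq}, we find for $|z|\leq1$ that
\begin{align*}
F_j(z)&=1-\frac1{2N\ell}\int e^{-\ell|z-z'|/\sigma}G(z-z')V(z')F_j(z')\,dz'+O(\sqrt\sigma)\\
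&=1-\frac1{2R}\,G*(VF_j)(z)+O(\sqrt\sigma).
\end{align*}
Since \eqref{fredholm} is invertible, $\|F_j-f\|_{L^\infty(B_1)}\leq C\sqrt\sigma$.
Therefore,
\begin{equation}\label{charge}
q_j=\frac b2+O(\sqrt\sigma)\qquad\text{for regular }j .
\end{equation}

Next, we introduce the bounded Lipschitz kernel $g_\sigma$ and the function $S_Y$,
\[
g_\sigma(x)=\frac{e^{-|x|/\sigma}}{4\pi\sigma^2(|x|\vee\sigma^5)},\qquad
S_Y(x)=\frac1N\sum_jg_\sigma(x-y_j).
\]
Let $x$ be free for $Y$, and write
\[
F(x)\Upsilon_Y(x)=\frac1N\sum_j\frac1{2\sigma^2}
\int G_\sigma(x-y_j-\ell z)V(z)F_j(z)\,dz .
\]
If $|x-y_j|>2\sigma^5$, the $j$-th summand differs from $q_jg_\sigma(x-y_j)$ by
at most $C_\sigma\ell$. Otherwise, both expressions are bounded by
$C\sigma^{-2}/(|x-y_j|\vee\ell)$. By \eqref{free}, the latter indices contribute
at most $C\sigma^{-2}(\ell^{1/4}+\sigma^{5/2})\leq C\sqrt\sigma$. Combining this
with \eqref{charge} and $F(x)=1+O(\sqrt\sigma)$, we obtain
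\begin{equation}\label{ups}
\Big|\Upsilon_Y(x)-\frac b2S_Y(x)\Big|\leq C\sqrt\sigma\,(1+S_Y(x))+C_\sigma\iota(Y).
\end{equation}

\step{Passage to the limit.}
The functions $\Upsilon_Y$ and $S_Y$ are bounded by $C_\sigma$. By
\eqref{apriori} and \eqref{rare}, the configurations excluded in \eqref{ups}
contribute $o(1)$ to their expectations. Moreover,
\[
\la S_Y(x_1)\ra\to I_\sigma:=\int\la|u|^2,g_\sigma*|u|^2\ra\,d\mu .
\]
Hence $\liminf\la\Upsilon_Y(x_1)\ra\geq\frac b2I_\sigma-C\sqrt\sigma(1+I_\sigma)$.
As $\sigma\to0$, the kernels $g_\sigma$ form an approximate identity with
$\int g_\sigma\leq1$. Thus $I_\sigma\to\int\|u\|_4^4\,d\mu$ by dominated
convergence. In \eqref{split} and \eqref{kin}, we now let $N\to\infty$, then
$\sigma\to0$, and finally let $\Pi$ increase to the identity. This proves
\eqref{goal}.
\end{proof}

\section{Tunneling estimates}\label{sec-tunnel}

In this section, we prove part (i) of Theorem \ref{thm-phase}, with
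\begin{equation}\label{constants}
c=\alpha/32,\qquad\nu_0=128/\alpha .
\end{equation}
The rank of $P_N$ can be much larger than $\tau_N$, so we cannot sum estimates
for individual eigenfunctions. We use the following version of Agmon's estimate
for the whole projection.

\begin{lemma}\label{lem-agmon}
Let $\varphi$ and $Z$ be bounded, real, symmetric functions on $\R^{3N}$, with
$\varphi$ Lipschitz and $\varphi Z=0$. Suppose that
$\tH_N+Z-|\nabla\varphi|^2\geq Ne_1+\eta$ on $L^2_s(\R^{3N})$ for some $\eta>0$.
Then $\|e^\varphi P_N\|\leq\|Z\|_\infty/\eta$.
\end{lemma}

\begin{proof}
Let $H'=\tH_N+Z$. For $v_t=e^{-tH'}v$ and $t>0$,
\[
\frac d{dt}\|e^\varphi v_t\|^2
=-2\big\la e^\varphi v_t,(H'-|\nabla\varphi|^2)e^\varphi v_t\big\ra .
\]
Hence $\|e^\varphi e^{-tH'}v\|\leq e^{-t(Ne_1+\eta)}\|e^\varphi v\|$. If
$\Psi=P_N\Psi$, then $\|e^{t\tH_N}\Psi\|\leq e^{tNe_1}\|\Psi\|$, so
$e^{-tH'}e^{t\tH_N}\Psi\to0$ as $t\to\infty$. Differentiating this expression
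gives
\[
\Psi=\int_0^\infty e^{-tH'}Z\,e^{t\tH_N}\Psi\,dt .
\]
We multiply by $e^\varphi$ and use that $e^\varphi Z=Z$.
\end{proof}

\subsection{The macroscopic barrier}
Choose a continuous $\xi\geq0$ which equals $C_1$ on $[0,\delta-5\kappa]$ and
vanishes on $[\delta-4\kappa,\infty)$. By \eqref{coer2} and Lemma \ref{lem-low},
we have $\tE+\xi(\theta_s)\geq e_2$ on $\cS_K$. We apply Proposition
\ref{prop-lower} and \eqref{law} to the ground states of $\tH_N+N\xi(\Theta)$,
along any subsequence where their energy is at most $Ne_2$. This shows that
\[
\tH_N+N\xi(\Theta)\geq N(e_2-o(1)).
\]
The function $\Theta$ has Lipschitz constant at most $N^{-1/2}\|\nabla\chi_s\|_2$.
For small $\epsilon>0$, the weight
\[
\varphi=\epsilon N\min\{(\Theta-\delta+4\kappa)_+,2\kappa\}
\]
therefore satisfies $|\nabla\varphi|^2\leq N(e_2-e_1)/3$. Lemma \ref{lem-agmon},
with $Z=N\xi(\Theta)$ and $\eta=N(e_2-e_1)/3$, gives
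\begin{equation}\label{macro}
\|\1(\Theta\geq\delta-2\kappa)P_N\|\leq Ce^{-2\kappa\epsilon N}.
\end{equation}

\subsection{Droplets}
We first cover $\cD$ by finitely many simple sets. Put
$n(r)=\lceil\nu+KNr^{3/2}\rceil$, and let
\[
\cD_{y,r}=\big\{X:\ d_y(x_j)\leq3r\text{ for at least }n(r)\text{ indices }j\big\}.
\]

\begin{lemma}\label{lem-cover}
For large $N$, the set $\cD$ is covered by at most $C\ell^{-3}$ sets
$\cD_{y,r}$, each with $r\leq\frac12$, $n(r)\leq N$ and $r^{n(r)}\leq\ell^{\nu/2}$.
\end{lemma}

\begin{proof}
Suppose that \eqref{dilute} fails for $X$ at $(y_0,r_0)$. Then
$Kr_0^{3/2}<1$, so $r_0\leq\frac12$. Choose $r=2^i\ell$ with $r\leq r_0<2r$.
In a fixed $r$-net of $[0,1]^3$ with at most $Cr^{-3}$ points, choose $y$ with
$d_y(y_0)\leq r$. Then $X\in\cD_{y,r}$, and in particular $n(r)\leq N$.
Summing over $i$ gives the number of sets.

If $r\leq\sqrt\ell$, the last inequality follows from $n(r)\geq\nu$. Otherwise,
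$r^{n(r)}\leq2^{-N\ell^{3/4}}$, and we use that
$\nu\log(1/\ell)=o(N\ell^{3/4})$.
\end{proof}

Fix one of these sets, and write $n=n(r)$. We measure the size of the droplet by
\[
\varrho(X)=\min_{|I|=n}\Big(\sum_{j\in I}d_y(x_j)^2\Big)^{1/2}.
\]
This function is symmetric and has Lipschitz constant at most $1$ on $\R^{3N}$.
By the Cauchy-Schwarz inequality, $\sum_jd_y(x_j)^{-2}\geq n^2/\varrho^2$. Thus
\eqref{hardy} and \eqref{coer} imply that
\begin{equation}\label{barrier}
\tH_N\geq\frac{2\alpha^2n^2}{\varrho^2}-(C_0+2)N .
\end{equation}
Let $\varrho_*=\alpha n/\sqrt{C_1N}$, and define
\[
\varphi=\alpha n\log_+\frac{\varrho_*}{\varrho\vee(3r\sqrt n)},\qquad
Z=C_1N\,\1(\varrho\geq\varrho_*).
\]
Then $\varphi Z=0$, $|\nabla\varphi|^2\leq\alpha^2n^2/\varrho^2$, and
$\alpha^2n^2/\varrho^2+Z\geq C_1N$. It follows from \eqref{barrier} that
\[
\tH_N+Z-|\nabla\varphi|^2\geq(|e_*|+1)N\geq Ne_1+N .
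\]
Hence $\|e^\varphi P_N\|\leq C_1$ by Lemma \ref{lem-agmon}.

On $\cD_{y,r}$ we have $\varrho\leq3r\sqrt n$. Using $n\geq KNr^{3/2}$ and
$K\geq9C_1/\alpha^2$, we obtain
\[
\|\1_{\cD_{y,r}}P_N\|\leq C_1\Big(\frac{9C_1Nr^2}{\alpha^2n}\Big)^{\alpha n/2}
\leq C_1r^{\alpha n/4}\leq C_1\ell^{\alpha\nu/8}.
\]
Consequently, $\|\1_\cD P_N\|\leq C\ell^{\alpha\nu/8-3}$. Together with
\eqref{macro} and $N=A\nu/\ell$, this gives
\[
\|(H_N-\tH_N)P_N\|\leq C\nu\,\ell^{\alpha\nu/8-7}+CNe^{-2\kappa\epsilon N}.
\]
We compare this with $\tau_N^{-2}=\ell^{\alpha\nu/16}$. Since $\alpha\nu\geq128$,
the first term is at most $C\nu\ell^{\alpha\nu/128}\tau_N^{-2}=o(\tau_N^{-2})$.
The second term is $o(\tau_N^{-2})$ because $\nu\log(1/\ell)=o(N)$. This proves
Theorem \ref{thm-phase}(i).\qed

\section{Metastability for long times}\label{sec-meta}

We still have to show that the initial data lie asymptotically in the range of
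$P_N$. After that, the main theorems follow from conservation of the auxiliary
energy.

\subsection{Factorized initial data}

\begin{lemma}\label{lem-trial}
Let $\phi\in\cS$ with $\|\phi\|_{H^1}^2\leq C_1$. There are normalized $\Psi_N$
which satisfy \eqref{gas}, with the $K$ of Section \ref{sec-stab}, and
$\|\Psi_N-\phi^{\otimes N}\|\to0$.
\end{lemma}

\begin{proof}
Write $\Xi=\phi^{\otimes N}$ and $\rho=|\phi|^2$. By \eqref{hardy}, the set
$\{d_y\leq3r\}$ has $\rho$-measure at most $9C_1r^2/(4\alpha^2)\leq Kr^2/4$.
Since $\binom Nn\leq(3N/n)^n$, the sets of Lemma \ref{lem-cover} satisfy
$\|\1_{\cD_{y,r}}\Xi\|^2\leq r^{n(r)/2}$. Thus
\begin{equation}\label{prodbad}
\|\1_\cD\Xi\|^2\leq C\ell^{\nu/4-3}\leq C\ell^{29}.
\end{equation}

\step{(A) The case $R=\infty$.}
Here $b=\int V$, and $\rho\in L^2$. We can take $\Psi_N=\Xi$.

\step{(B) The case $R<\infty$.}
Let $\lambda=\ell^{9/10}$, and let $\vartheta\in C_c^\infty(B_1)$ be real,
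radial, and equal to $1$ near the origin. We put
\[
\omega(x)=(1-f(x/\ell))\,\vartheta(x/\lambda),\qquad
J=1-\sum_{i<j}\omega(x_i-x_j),\qquad\Psi_N=\frac{J\Xi}{\|J\Xi\|}.
\]
By \eqref{scatt}, $|1-f(z)|\leq C(1+|z|)^{-1}$ and
$|\nabla f(z)|\leq C(1+|z|)^{-2}$. Hence $|\omega|\leq C$,
$|\nabla\omega|\leq C/\ell$, and $N\int|\nabla\omega|^2\to R\int|\nabla f|^2$.

Call two points close if their distance is at most $\lambda$. A point with law
$\rho$ is close to a given point with probability at most $C\lambda^2$. Two
independent such points are close with probability at most
$C\lambda^3\|\rho\|_2^2$. Fix $x_1$, or both $x_1$ and $x_2$, and let the other
points be independent with law $\rho$. Consider the number of close pairs which
contain at least one random point. Uniformly in the fixed points, its second
moment is at most
\begin{equation}\label{pairs}
C\big(N\lambda^2+N^2\lambda^3+N^3\lambda^5+N^4\lambda^6\big)\to0 .
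\end{equation}
It follows that $(J-1)\Xi$, $(J-1)\nabla_{x_1}\Xi$ and $(J-1)U(x_1)^{1/2}\Xi$
tend to zero in $L^2$. Furthermore,
\begin{align*}
\|\Xi\nabla_{x_1}J\|^2
&=(N-1)\iint|\nabla\omega(x-y)|^2\rho(x)\rho(y)+O(N^2\ell^{-2}\lambda^5)\\
&\to R\,\|\rho\|_2^2\int|\nabla f|^2 .
\end{align*}
The function $\Xi\nabla_{x_1}J$ vanishes unless $x_1$ is close to another point.
On that set, $\nabla_{x_1}\Xi$ has squared norm $O(N\lambda^2)$. Hence the cross
term in $\|\nabla_{x_1}(J\Xi)\|^2$ tends to zero. Using \eqref{pairs} with
$x_1$ and $x_2$ fixed, we also get
\[
\la J\Xi,V_\ell(x_1-x_2)J\Xi\ra\to\|\rho\|_2^2\int Vf^2 .
\]
Testing $-\Delta(1-f)=\frac1{2R}Vf$ with $1-f$ gives
$R\int|\nabla f|^2+\frac12\int Vf^2=\frac b2$. Therefore, the energy per particle
converges to $\cE(\phi)$. Finally, $|J|\leq C\ell^{-2}$, so \eqref{prodbad}
gives the last condition in \eqref{gas}.
\end{proof}

\subsection{Concentration of the energy}

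\begin{lemma}\label{lem-conc}
Let $\phi\in\cB$ with $\cE(\phi)<e_1$, and let the normalized vectors $\Psi_N$
satisfy \eqref{gas} with the $K$ of Section \ref{sec-stab}. Then
$N^{-1}\la\Psi_N,\tH_N\Psi_N\ra\to\cE(\phi)$, and for every $\epsilon>0$,
\[
\big\|\1\big(|\tH_N/N-\cE(\phi)|>\epsilon\big)\Psi_N\big\|\to0 .
\]
\end{lemma}

\begin{proof}
Let $Q_k=|\phi\ra\la\phi|^{\otimes k}$ act on the first $k$ variables. The first
condition in \eqref{gas} implies that $\|Q_k\Psi_N-\Psi_N\|\to0$. Thus
\eqref{dF} holds with $\mu=\delta_\phi$. The first claim now follows from
\eqref{gas}, \eqref{law} and Lemma \ref{lem-low}.

Put $L=\tH_N/N+C_0+2\geq1$ and $a=\cE(\phi)+C_0+2$, and let
$\Xi_N=L^{-1}\Psi_N$. Every subsequence has a further subsequence along which
$(\Xi_N)$ has a de Finetti measure $\mu$, and
\[
\la\Psi_N,\Xi_N\ra=\la\Xi_N,L\,\Xi_N\ra\to z\in[0,1].
\]
For every $k$,
\[
z^2\leq\lim\|Q_k\Xi_N\|^2=\int|\la\phi,u\ra|^{2k}d\mu(u).
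\]
Letting $k\to\infty$, we see that $\mu$ gives mass at least $z^2$ to the
multiples of $\phi$. Since $\tE+C_0\geq0$ on $\cS_K$, Proposition
\ref{prop-lower} yields $z\geq az^2$. Hence
$\limsup\la\Psi_N,L^{-1}\Psi_N\ra\leq1/a$. As $\la\Psi_N,L\Psi_N\ra\to a$, we
conclude that
\[
0\leq\big\la\Psi_N,(L-a)^2L^{-1}\Psi_N\big\ra
=\big\la\Psi_N,(L-2a+a^2L^{-1})\Psi_N\big\ra\to0 .
\]
The second claim follows from the spectral theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm-phase}}
Part (i) was proved in Section \ref{sec-tunnel}. Since $e^{-it\tH_N}$ commutes
with $P_N$, Duhamel's formula gives
\begin{equation}\label{duhamel}
\|(e^{-itH_N}-e^{-it\tH_N})P_N\|\leq|t|\,\tau_N^{-2}.
\end{equation}
This is the first bound in (ii). Next, $\|\tH_N-H_N\|\leq CN\ell^{-3}$, and
$\tau_N^{-1}\leq\ell^4$ by \eqref{constants}. Using (i), \eqref{duhamel} and the
conservation of $H_N\leq\tH_N$, we obtain
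\[
\la\Psi(t),\tH_N\Psi(t)\ra\leq Ne_1+\|(\tH_N-H_N)\Psi(t)\|
\leq Ne_1+\tau_N^{-2}+CN\ell .
\]
The second bound in (ii) follows from \eqref{coer}.

For (iii), we apply Lemmas \ref{lem-low}, \ref{lem-trial} and \ref{lem-conc} to
a minimizer of $\cE$ in $\cB$. This gives $\limsup E_N/N\leq e_0$. By Lemma
\ref{lem-low}, $\tE\geq e_0$ on $\cS_K$, with equality only at minimizers of
$\cE$ in $\cB$. Proposition \ref{prop-lower} now gives both the limit of $E_N/N$
and the statement on de Finetti measures. Since $\Phi_N=P_N\Phi_N$ for large
$N$, the bound on $(H_N-E_N)\Phi_N$ follows from (i).

Part (iv) follows from Lemmas \ref{lem-low}, \ref{lem-trial} and
\ref{lem-conc}.\qed

\subsection{Proof of Theorem \ref{thm-life}}
We first prove (b). Choose $\cE(\phi)<e_1<e_2<e_*$. By Lemma \ref{lem-trial} and
unitarity, we may assume that $\Psi_N$ is a gas state. We construct $\tH_N$ with
$K$ so large that \eqref{gas} holds.

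By Lemma \ref{lem-conc}, there are $\epsilon_N\to0$ such that
\[
\Psi_N'=\1\big(\tH_N\leq N(\cE(\phi)+\epsilon_N)\big)\Psi_N
\]
satisfies $\|\Psi_N'-\Psi_N\|\to0$. For large $N$, the vector
$\widetilde\Psi_N=e^{-it_N\tH_N}\Psi_N'$ lies in the range of $P_N$. By
\eqref{duhamel},
\[
\|e^{-it_NH_N}\Psi_N-\widetilde\Psi_N\|\to0,\qquad
\limsup\frac1N\la\widetilde\Psi_N,\tH_N\widetilde\Psi_N\ra\leq\cE(\phi).
\]
We apply Proposition \ref{prop-lower} to $\widetilde\Psi_N$. It gives the
asserted convergence along a subsequence, with a probability measure $\mu$ on
$\cS_K$ such that
\[
\int\cE\,d\mu\leq\int\tE\,d\mu\leq\cE(\phi).
\]
By \eqref{macro}, $\|\1(\Theta\geq\delta-2\kappa)e^{-it_NH_N}\Psi_N\|\to0$.
Thus \eqref{law} shows that $\theta_s(u)\leq\delta-2\kappa$ for $\mu$-almost
every $u$. This argument applies to every sufficiently small $s$, with the same
$\kappa$ and $\mu$, because neither $e^{-it_NH_N}\Psi_N$ nor $\tau_N$ depends on
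$s$. Letting $s\to0$ along a sequence, we conclude that $\mu$ is carried by
$\cB$. This proves (b).

For (a), we use the well from Lemma \ref{lem-local}. Every measure $\mu$ in (b)
is then carried by the multiples of $\phi$. Hence
$\gamma_N^{(k)}(t_N)\to|\phi\ra\la\phi|^{\otimes k}$ for every sequence with
$|t_N|\leq\tau_N$, which is the uniform convergence claimed in (a).\qed

\end{document}
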